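\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\W}{\mathcal W}
\newcommand{\V}{\mathcal V}
\newcommand{\M}{\mathcal M}

\title{Sharp maximal and variational estimates for averages over Cantor sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Singular measures on the line with an $L^p$ bounded maximal operator have been known in dimensions above $1/2$. We construct them in every dimension $\alpha\in(0,1)$, with boundedness for all $p\ge1/\alpha$. No larger range is possible, so the least dimension compatible with an $L^p$ maximal theorem on $\R$ is exactly $1/p$. We also determine, up to endpoints, the $r$-variation bounds for these measures when $p\le2/\alpha$. The proof joins a square function estimate in the dilation parameter to a positive maximal function by mixed-norm interpolation.
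\end{abstract}

\maketitle

\section{Introduction}

Maximal averages over singular measures have been a central subject in differentiation theory since the spherical maximal theorem of Stein \cite{St} and its planar counterpart due to Bourgain \cite{Bo1}. These results depend on curvature. Rubio de Francia \cite{RdF} showed that curvature may be replaced by Fourier decay of order greater than $1/2$. On the real line neither is available, since a measure with that much decay has an $L^2$ density.

For a finite measure $\nu$ on $[1,2]$, write
\[
A^\nu_tf(x):=\int f(x+ta)\,d\nu(a),\quad
\M_\nu f:=\sup_{t>0}|A^\nu_tf|,\quad
M_\nu f:=\sup_{1\le t\le2}|A^\nu_tf|.
\]
{\L}aba and Pramanik \cite{LP}, answering a question of Aversa and Preiss, proved that maximal theorems hold for certain singular measures on $\R$. Their random Cantor measures have any dimension $\alpha\in(2/3,1]$, and the estimates hold for $p>(2-\alpha)/\alpha$. Shmerkin and Suomala \cite{SS} reached every $\alpha>1/2$. They obtained $L^2$ bounds, and in some cases a range of $p$ that is optimal apart from the endpoint. {\L}aba \cite{La} used $\Lambda(p)$ decoupling to treat measures of arbitrarily small dimension, but her estimates lose an arbitrarily small amount of regularity and do not give $L^p$ boundedness.

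These works leave open how small the dimension can be for a given $p$. To our knowledge, no measure of dimension at most $1/2$ was known to satisfy a maximal theorem for any finite $p$. We give a complete answer.

\subsection{$L^p$ bounds}

\begin{thm}\label{main}
Let $0<\alpha<1$. There is a probability measure $\mu$ on $[1,2]$, whose support has Hausdorff and Minkowski dimension $\alpha$, such that
\[
\|\M_\mu f\|_p\le C\|f\|_p,\qquad 1/\alpha\le p\le\infty .
\]
If $p<1/\alpha$, then $M_\nu$ is unbounded on $L^p(\R)$ for every probability measure $\nu$ on $[1,2]$ carried by a set of Hausdorff dimension at most $\alpha$.
\end{thm}

We prove the inequality for $f\in C_c(\R)$. It extends to nonnegative lower semicontinuous functions by monotone convergence, and then to Borel functions by majorization. The usual density argument shows that $A^\mu_tf\to f$ almost everywhere as $t\to0$, for Borel $f\in L^{1/\alpha}(\R)$.

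Iterating in each coordinate gives a multi-parameter theorem. Its sharpness is checked in Section~\ref{s:nec}.

\begin{cor}\label{cor}
Let $0<s<d$. There is a probability measure $\nu$ on $[1,2]^d$, with support of dimension $s$, such that
\[
f\mapsto\sup_{t_1,\dots,t_d>0}\Big|\int f(x_1+t_1a_1,\dots,x_d+t_da_d)\,d\nu(a)\Big|
\]
is bounded on $L^p(\R^d)$ for $p\ge d/s$. No measure of dimension $s$ allows a smaller $p$.
\end{cor}

\subsection{Variational bounds}
For a function $F$ on $[1,2]$, let
\[
\|F\|_{\V^r}:=\sup|F|+\sup_{t_1<\dots<t_L}\Big(\sum_j|F(t_{j+1})-F(t_j)|^r\Big)^{1/r}.
\]
The operator $V_rf(x):=\|t\mapsto A^\mu_tf(x)\|_{\V^r}$ dominates $M_\mu f(x)$. Such operators were studied for spheres in \cite{JSW,BORSS} and for tori in \cite{LLZZ}.

\begin{thm}\label{var}
Let $\mu$ be the measure constructed for Theorem~\ref{main}, and let $1/\alpha<p<\infty$ and $1\le r<\infty$. Then $V_r$ is bounded on $L^p(\R)$ if
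\[
\frac1r<\min\Big\{\frac\alpha2,\ 1-\frac1{\alpha p},\ \frac1p\Big\},
\]
and it is unbounded if $1/r>\min\{\alpha/2,\,1-1/(\alpha p)\}$.
\end{thm}

\subsection{Further directions}
Theorem~\ref{var} is sharp up to endpoints for $p\le2/\alpha$. For larger $p$ we have not determined the optimal $r$. Our measures are neither Ahlfors regular nor self-similar, and we do not know whether the range $p>1/\alpha$ can be achieved within these classes for every $\alpha$.

\subsection{Key ingredients of the proofs}
We take the embedding \eqref{embed} and its use for variational bounds from J.~Lee, S.~Lee, Zhang and Zhao \cite{LLZZ}, whose strategy resembles ours. They embed a variation norm in Lebesgue norms over the parameter space. Where local smoothing alone falls short, they add a square function estimate that comes from orthogonality in the parameters, and they interpolate in mixed norms.

Local smoothing falls short here as well. An $L^p_{x,t}$ estimate strong enough to control $M_\mu$ would also control $V_p$, and this forces $p\ge2/\alpha$.

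\subsubsection*{Weighted square function}
We treat the generations of the Cantor set one at a time, as in {\L}aba--Wang \cite{LW} and {\L}aba \cite{La}. At each generation, a $\Lambda(q)$ inequality in the sense of Bourgain \cite{Bo2} gives a square function estimate in $t$, for fixed $x$. We iterate these estimates against a negative power of a \emph{positive} average. The weight records how many branches are active, much as the multiplicity does in refined decoupling \cite{GIOW}. Mixed-norm interpolation then yields a Nikodym-type inequality on $L^{1+1/\alpha}$, in which each branch may carry its own function.

\subsubsection*{Sampling}
To pass from $1+1/\alpha$ to $1/\alpha$, we use that all branches see the same function. The last generation acts as an averaging sampler, a notion from theoretical computer science (see \cite{Zu}): for any function, very few branches miscalculate its mean. We apply the Nikodym inequality to those branches only.

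\subsection{Organization of the paper}
Section~\ref{s:pre} constructs $\mu$. The square function estimates are in Section~\ref{s:sq}, and the maximal bound is proved in Section~\ref{s:mix}. Section~\ref{s:var} deals with variation, and Section~\ref{s:nec} contains the counterexamples.

\subsection{Notation}
\begin{itemize}
\item We fix $\alpha$ and put $q:=2/\alpha$ and $p_1:=1+1/\alpha=1+q/2$.
\item We write $e(s):=e^{2\pi is}$ and $\psi_\ell:=\ell^{-1}\psi(\cdot/\ell)$. The symbol $\E$ with a subscript denotes a uniform average.
\item We set $\zeta(y):=(1+|y|)^{-2}$. We fix a Schwartz function $\Phi\ge0$ with $\Phi\ge1$ on $[-3,3]$ and $\widehat\Phi$ supported in $[-1,1]$.
\item The constants $C,c>0$, and those implicit in $\lesssim$, may depend on $\mu$ and on the exponents, but not on generations or frequencies.
\end{itemize}

\section{Random Cantor measures and analytic preliminaries}\label{s:pre}

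\subsection{The construction}
Let
\[
b_n:=2^n,\quad k_n:=\lceil2^{\alpha n+\sqrt n}\rceil,\quad N_n:=b_1\cdots b_n,\quad K_n:=k_1\cdots k_n,
\]
with $N_0=K_0=1$. Then $N_n=2^{n(n+1)/2}$ and $k_n\le b_n^2$, and
\begin{equation}\label{size}
2^{\frac23n^{3/2}}N_n^\alpha\le K_n\le2^{n^{3/2}+n}N_n^\alpha .
\end{equation}
The surplus on the left is too small to change the dimension, but it outweighs every loss of the form $2^{Cn}$.

Let $\W_n:=\prod_{j\le n}\{1,\dots,k_j\}$ be the set of words of length $n$. Let $\W$ be the set of infinite words, with the uniform product measure. We write $w\succ u$ if $w$ extends $u$, and $w|j$ for the first $j$ letters of $w$. The children of $u\in\W_{n-1}$ are the words $ui$ with $1\le i\le k_n$.

For every $n\ge1$ and $u\in\W_n$, choose a digit $d_u\in\{0,\dots,b_n-1\}$ uniformly and independently. For a finite or infinite word $w$, put
\[
a_w:=1+\sum_jd_{w|j}/N_j .
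\]
If $w\succ u\in\W_n$, then $0\le a_w-a_u\le1/N_n$. Let $\mu$ be the distribution of $a_w$ for $w\in\W$, and define
\[
\mu_n:=\E_{u\in\W_n}N_n\mathbf 1_{[a_u,a_u+1/N_n)},\qquad\sigma_n:=\mu_n-\mu_{n-1}.
\]
Then $\mu_n\to\mu$ weakly. The function $\mu_n$ has supremum at most $N_n$ and total variation at most $2N_n$. Since $\log K_n/\log N_{n-1}\to\alpha$, the support of $\mu$ has upper Minkowski dimension at most $\alpha$.

\subsection{Two almost sure properties}

\begin{lem}\label{lambda}
Almost surely there is a constant $C$ such that, for all $n\ge1$, $u\in\W_{n-1}$ and $c_i\in\mathbb C$,
\[
\int_0^1|\E_ic_ie(d_{ui}t)|^q\,dt\le Cb_n^{-1}(\E_i|c_i|^2)^{q/2}.
\]
\end{lem}

\begin{proof}
We use the restricted isometry property of random Fourier samples (\cite[Theorem~12.31]{FR}; see also \cite{RV}). It states the following. If $d_1,\dots,d_k$ are independent and uniform in $\mathbb Z/b\mathbb Z$ and $k\ge Cs\log^4b$, then, outside an event of probability $b^{-\log^3b}$,
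\[
\E_i\Big|\sum_{l\in S}z_le(ld_i/b)\Big|^2\le2\sum_{l\in S}|z_l|^2
\]
for all $z_l\in\mathbb C$ and all $S\subset\mathbb Z/b\mathbb Z$ with $\#S\le s$.

Take $b=b_n$, $k=k_n$ and $s=\lceil b^\alpha\rceil$. The condition on $k$ holds for large $n$. Since $K_n\le4^{n^2}$, the Borel--Cantelli lemma gives the inequality at every $u\in\W_{n-1}$ once $n$ is large.

Assume $\E_i|c_i|^2=1$, and set $\hat c(l):=\E_ic_ie(ld_{ui}/b)$. By duality, the squares of the $s$ largest values of $|\hat c|$ have sum at most $2$. Each remaining value is therefore at most $(2/s)^{1/2}$. As $s^{q/2}\ge b$, we get
\[
\sum_{l\bmod b}|\hat c(l)|^q\le2^{q/2}+b(2/s)^{q/2}\le2^{1+q/2}.
\]
Apply this to $c_ie(d_{ui}\tau/b)$ and integrate over $\tau\in[0,1]$. The finitely many small $n$ only affect $C$.
\end{proof}

For $u\in\W_m$ and $j\ge m$, let $\mu^u_j$ be the average, over $v\in\W_j$ with $v\succ u$, of the uniform probability densities on $N_m(a_v-a_u)+[0,N_m/N_j)$. Thus
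\begin{equation}\label{disint}
\int f\,d\mu_j=\E_{u\in\W_m}\int_0^1f(a_u+s/N_m)\,d\mu_j^u(s).
\end{equation}
Given $1\le m<n$, we write
\[
B:=N_n/N_m,\qquad\kappa:=K_n/K_m,\qquad\sigma^u:=\mu_n^u-\mu^u_{n-1}.
\]
Note that $B\ge2^n$ and $B^\alpha\le\kappa\le B^2$. We call the intervals $[l/B,(l+1)/B)\subset[0,1]$ \emph{cells}. Both $\mu^u_n$ and $\mu^u_{n-1}$ are constant on cells.

\begin{lem}\label{sample}
Almost surely, the following holds for all large $n$ and all $1\le m<n$. Let $\phi\in L^1[0,1]$ be real, with all cell averages at most $H$ in absolute value. Then all but at most $B^2$ words $u\in\W_m$ satisfy
\[
\Big|\int\phi\,d\sigma^u\Big|\le6n^2\bigg(\Big(\frac H\kappa\int|\phi|\,d\mu^u_{n-1}\Big)^{1/2}+\frac H\kappa\bigg).
\]
\end{lem}

\begin{proof}
We may take $H=1$ and replace $\phi$ by its cell averages. Condition on the digits of generations less than $n$, and fix $\phi$. Then
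\[
\kappa\int\phi\,d\sigma^u=\sum_{v\in\W_n,\ v\succ u}(X_v-\E X_v),
\]
where $X_v$ is the value of $\phi$ on the cell of $v$. The variables $X_v$ are independent and bounded by $1$. Their variances have sum at most $Y:=\kappa\int|\phi|\,d\mu^u_{n-1}$. By Bernstein's inequality, the sum exceeds $(6n^2Y)^{1/2}+4n^2$ in modulus with probability at most $2e^{-3n^2}\le(2K_n)^{-1}$.

These events are independent for different $u$. Hence the probability that $B^2$ of them occur is at most $K_m^{B^2}(2K_n)^{-B^2}\le2^{-B^2}$.

At most $(3B^2)^B$ of the functions $\phi$ take values in $\kappa^{-1}\mathbb Z$, and $(3B^2)^B2^{-B^2}$ is summable over the pairs $m<n$. The Borel--Cantelli lemma therefore handles all these functions at once. For a general $\phi$, round its values toward zero. This does not increase $|\phi|$, and it changes $\int\phi\,d\sigma^u$ by at most $2/\kappa$.
\end{proof}

From now on we fix digits for which both lemmas hold.

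\subsection{Embedding of the variation norm}
For $F\in C^1[1,2]$ and $\lambda\ge1$,
\begin{equation}\label{embed}
\|F\|_{\V^q}^q\lesssim\lambda\int_1^2\big(|F|^q+|\lambda^{-1}F'|^q\big)\,dt .
\end{equation}
For the variation seminorm this is \cite[Lemma~2.9]{LLZZ}, which is based on \cite[p.~6729]{JSW}. The supremum is at most the seminorm plus $\|F\|_q$.

\section{Square function estimates}\label{s:sq}

\subsection{A single generation}

\begin{lem}\label{onestep}
Let $u\in\W_{j-1}$ and $\omega>0$. Let $h_1,\dots,h_{k_j}$ be bounded functions with $\operatorname{supp}\widehat{h_i}\subset\omega[d_{ui}-1,d_{ui}+3]$. Suppose that $W>0$ satisfies $W(t)\le(1+\omega|t-s|)^{2q}W(s)$ for all $s,t$. Then
\[
\int_\R|\E_ih_i|^qW\,dt\le Cb_j^{-1}\int_\R(\E_i|h_i|^2)^{q/2}W\,dt .
\]
\end{lem}

\begin{proof}
Rescale so that $\omega=1$. Write $h_i(t)=e(d_{ui}t)g_i(t)$. Then $g_i=g_i*\psi$ for a fixed Schwartz function $\psi$. By H\"older's inequality,
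\[
|\E_ih_i(t)|^q\lesssim\int|\psi(t-s)|\,|\E_ig_i(s)e(d_{ui}t)|^q\,ds .
\]
Multiply by $W(t)$, use the hypothesis on $W$, and integrate in $t$ first. The function $t\mapsto\E_ig_i(s)e(d_{ui}t)$ has period $1$, and $\psi$ decays rapidly. So Lemma~\ref{lambda} bounds the $t$-integral by $Cb_j^{-1}(\E_i|g_i(s)|^2)^{q/2}W(s)$.
\end{proof}

\subsection{Iteration with a positive weight}
For $z\in\mathbb C$ and $v>0$, set
\[
\Psi(z,v):=|z|^qv^{1-q/2},
\]
and let $\Psi(0,0):=0$. Since $|z|^2=\Psi(z,v)^{2/q}v^{1-2/q}$, H\"older's inequality on any probability space gives
\begin{equation}\label{holder}
\Psi(\E z,\E v)\le(\E|z|^2)^{q/2}(\E v)^{1-q/2}\le\E\,\Psi(z,v).
\end{equation}

\begin{prop}\label{weighted}
Let $n\ge1$ and $1\le\lambda\le N_n$, and let $I$ be one of the intervals $\pm[\lambda,(1+2^{-n})\lambda]$. Let $(f_w)_{w\in\W}$ and $(v_w)_{w\in\W}$ be uniformly bounded measurable families of functions. Assume that $\operatorname{supp}\widehat{f_w}\subset I$ and
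\begin{equation}\label{slow}
0\le v_w(y+h)\le(1+2^{-n}\lambda|h|)^4v_w(y),\qquad y,h\in\R,
\end{equation}
and that $f_w\equiv0$ whenever $v_w\equiv0$. Then
\[
\int_\R\int_1^2\Psi\big(\E_wf_w(x+ta_w),\E_wv_w(x+ta_w)\big)\,dt\,dx
\le\frac{2^{Cn}}\lambda\,\E_w\int_\R\Psi(f_w,v_w)\,dy .
\]
\end{prop}

\begin{proof}
By conjugation we may assume $I\subset(0,\infty)$. Fix a Schwartz function $\eta$ with $|\eta|\ge1$ on $[1,2]$ and $\operatorname{supp}\widehat\eta\subset[-1,1]$. For a finite word $u$, define
\begin{align*}
F_u(y,t)&:=\eta(t)\,\E_{w\succ u}f_w(y+t(a_w-a_u)),\\
G_u(y,t)&:=\E_{w\succ u}v_w(y+t(a_w-a_u)),
\end{align*}
and $X_u:=\iint_{\R^2}\Psi(F_u,G_u)$. Either $G_u>0$ everywhere, or $F_u$ and $G_u$ both vanish identically. The substitution $y=x+t$ shows that the integral in the statement is at most $X_\emptyset$, where $\emptyset$ is the empty word.

Let $m\le n$ be the largest integer with $N_m\le\lambda$. We claim that
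\begin{equation}\label{step}
X_u\le Cb_j^{-1}\E_iX_{ui},\qquad u\in\W_{j-1},\quad1\le j\le m .
\end{equation}
We may assume $G_u>0$. Fix $y$, put $\omega:=\lambda/N_j\ge1$, and set
\[
h_i(t):=F_{ui}(y+td_{ui}/N_j,t),\qquad\gamma_i(t):=G_{ui}(y+td_{ui}/N_j,t).
\]
Then $F_u(y,\cdot)=\E_ih_i$ and $G_u(y,\cdot)=\E_i\gamma_i$.

We check the hypotheses of Lemma~\ref{onestep}. If $w\succ ui$, then $N_j(a_w-a_u)$ lies in $[d_{ui},d_{ui}+1]\subset[0,2^n]$. Hence $\xi(a_w-a_u)\in\omega[d_{ui},d_{ui}+2]$ for $\xi\in I$. After allowing for the factor $\eta$, we see that $\widehat{h_i}$ is supported in $\omega[d_{ui}-1,d_{ui}+3]$. Moreover,
\[
2^{-n}\lambda(a_w-a_u)\le2^{-n}b_j\omega\le\omega .
\]
Thus \eqref{slow} shows that $W:=G_u(y,\cdot)^{1-q/2}$ is an admissible weight. By Lemma~\ref{onestep} and the second inequality in \eqref{holder},
\[
\int\Psi(F_u,G_u)(y,t)\,dt\le Cb_j^{-1}\E_i\int\Psi(h_i,\gamma_i)\,dt .
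\]
Integrating in $y$, and translating $y$ for each fixed $t$ and $i$, gives \eqref{step}.

For $u\in\W_m$, \eqref{holder} and a translation give
\[
X_u\le\|\eta\|_q^q\,\E_{w\succ u}\int\Psi(f_w,v_w)\,dy .
\]
Iterating \eqref{step} produces the factor $C^m/N_m$. Since $\lambda<2^{m+1}N_m$, this is at most $2^{Cn}/\lambda$.
\end{proof}

\section{Mixed-norm interpolation and summation over generations}\label{s:mix}

\subsection{A mixed-norm estimate}
An \emph{$n$-family} is a family $(f_w)_{w\in\W}$ in which $f_w$ depends only on $w|n$. Its $L^p$ norm is $(\E_w\|f_w\|_p^p)^{1/p}$.

\begin{prop}\label{mixed}
Let $0\le\beta\le2$ and $p=q-\beta(q/2-1)$. Let $(f_w)$ be an $n$-family of $L^p$ norm at most $1$, with $\operatorname{supp}\widehat{f_w}\subset[-N_n,N_n]$. Put $F(x,t):=\E_wf_w(x+ta_w)$ and
\[
D:=\sup_{\ell\ge1/N_n}\Big\|\sup_{1\le t\le2}\E_w(|f_w|*\zeta_\ell)^\beta(x+ta_w)\Big\|_{L^{p/\beta}_x},
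\]
with $D:=1$ when $\beta=0$. Then
\[
\|F\|_{L^p_x(\V^q_t)}\le2^{Cn}(1+D)^{1/2-1/q}.
\]
\end{prop}

\begin{proof}
Use a smooth partition of unity on $[-N_n,N_n]$. One piece is a fixed bump function near the origin. The other $O(n^22^n)$ pieces are adapted to intervals $I$ as in Proposition~\ref{weighted}.

The contribution of the first piece to $F$, together with its $t$-derivative, is $O(\E_w|f_w|*\zeta(x))$ for $t\in[1,2]$. This is acceptable.

Let $f_{w,I}$ be one of the other pieces, and let $F_I$ be its contribution to $F$. Put $\ell:=2^n/\lambda$ and $g_w:=|f_w|*\zeta_\ell$. Then
\[
|f_{w,I}|+\lambda^{-1}|f_{w,I}'|\lesssim g_w,
\]
and $v_w:=g_w^\beta$ satisfies \eqref{slow}. (We take $v_w=1$ if $\beta=0$.) Write $G(x,t):=\E_wv_w(x+ta_w)$ and $G^*(x):=\sup_{1\le t\le2}G(x,t)$. By \eqref{embed},
\[
\|F_I(x,\cdot)\|^q_{\V^q}\lesssim\Theta(x)\,G^*(x)^{q/2-1},
\]
where
\[
\Theta(x):=\lambda\int_1^2\big(\Psi(F_I,G)+\Psi(\lambda^{-1}\partial_tF_I,G)\big)\,dt .
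\]
Apply Proposition~\ref{weighted} to $(f_{w,I})$ and to $(\lambda^{-1}a_wf'_{w,I})$. Since $\Psi(g_w,v_w)=g_w^p$, we obtain $\|\Theta\|_1\le2^{Cn}$. Finally,
\[
\frac1p=\frac1q+\Big(\frac12-\frac1q\Big)\frac\beta p,
\]
so H\"older's inequality gives $\|F_I\|_{L^p(\V^q)}\le2^{Cn}D^{1/2-1/q}$. Summing over $I$ finishes the proof.
\end{proof}

\subsection{A Nikodym-type inequality}

\begin{prop}\label{nik}
Let $n\ge1$ and $1\le p\le p_1$. For $u\in\W_n$, let $h_u\ge0$ be constant on each interval $[l/N_n,(l+1)/N_n)$, $l\in\mathbb Z$. Then
\[
\Big\|\sup_{1\le t\le2}\E_uh_u(x+ta_u)\Big\|_{L^p_x}\le2^{Cn}N_n^{\frac{1+\alpha}p-\alpha}\big(\E_u\|h_u\|_p^p\big)^{1/p}.
\]
\end{prop}

\begin{proof}
Write $N=N_n$. Let $\mathcal N_p$ be the $L^p$ norm of the operator
\[
(f_w)\mapsto\sup_{1\le t\le2}\big|\E_w(f_w*\Phi_{1/N})(x+ta_w)\big|
\]
acting on $n$-families. If $w\succ u$, then $h_u(x+ta_u)\le h_u*\Phi_{1/N}(x+ta_w)$. So it is enough to bound $\mathcal N_p$.

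The operator is dominated pointwise by $CN\,\E_w|f_w|*\zeta(x)$. Hence $\mathcal N_p\lesssim N$ for every $p$.

Now apply Proposition~\ref{mixed} with $\beta=1$ and $p=p_1$ to the family $(f_w*\Phi_{1/N})$, where $(f_w)$ has norm $1$. For $\ell\ge1/N$, every function $g=|f|*\zeta_\ell$ satisfies $g\lesssim g*\Phi_{1/N}$ and $\|g\|_p\lesssim\|f\|_p$. Thus $D\lesssim\mathcal N_{p_1}$, and
\[
\mathcal N_{p_1}\le2^{Cn}(1+\mathcal N_{p_1})^{1/2-1/q}.
\]
Since $\mathcal N_{p_1}$ is finite, it follows that $\mathcal N_{p_1}\le2^{Cn}$.

Linearize the supremum and interpolate with $\mathcal N_1\lesssim N$. If $1/p=\theta+(1-\theta)/p_1$, then $\theta=(1+\alpha)/p-\alpha$, which is the stated exponent.
\end{proof}

\subsection{The local maximal operator}
Let $\mathfrak m_j$ denote the $L^p$ operator norm of $M_{\mu_j}$. It is finite because $\mu_j$ is bounded.

\begin{prop}\label{gen}
Let $1/\alpha\le p\le p_1$, let $n$ be large, and let $1\le m<n$. With $\rho:=B^{1/p}/\kappa$, we have
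\[
\|M_{\sigma_n}\|_{p\to p}\lesssim n^2\rho^{1/2}(\mathfrak m_m+\mathfrak m_{n-1})+B^CN_m^{\frac{1+\alpha}p-\alpha}K_m^{-\frac1p}.
\]
\end{prop}

\begin{proof}
Note that $1/\kappa\le\rho\le1$. We may assume that $f$ is real. Put $\delta:=1/N_m$ and $\phi_{y,t}(s):=f(y+t\delta s)$ for $s\in[0,1]$. By \eqref{disint},
\begin{equation}\label{rep}
A_t^{\sigma_n}f(x)=\E_{u\in\W_m}\int\phi_{x+ta_u,t}\,d\sigma^u .
\end{equation}

Fix an interval $J=[l\delta,(l+1)\delta)$, and let
\[
g_J:=\Big(\frac1\delta\int_{J+[0,2\delta]}|f|^p\Big)^{1/p}.
\]
For $(y,t)\in J\times[1,2]$, the cell averages of $|\phi_{y,t}|$ are at most $H:=B^{1/p}g_J$.

Suppose that $y/\delta$ and $t$ change by at most $\tau\le1$. By H\"older's inequality, the cell averages of $\phi_{y,t}$ and of $|\phi_{y,t}|$ then change by $O(B\tau^{1-1/p}g_J)$. Since $\kappa\le B^2$, there is a net of at most $B^C$ points in $J\times[1,2]$ that approximates all these averages to within $g_J/\kappa$.

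Let $\mathcal E_J\subset\W_m$ consist of the words that are exceptional in Lemma~\ref{sample} for some point of the net. Then $\#\mathcal E_J\le B^C$. If $u\notin\mathcal E_J$, the lemma and the identity $H/\kappa=\rho g_J$ give
\[
\Big|\int\phi_{y,t}\,d\sigma^u\Big|\lesssim n^2\rho^{1/2}\Big(\int|\phi_{y,t}|\,d\mu^u_{n-1}+g_J\Big)
\]
for all $(y,t)\in J\times[1,2]$. If $u\in\mathcal E_J$, the left side is at most $2Bg_J$.

Define
\[
g:=\sum_Jg_J\mathbf 1_J,\qquad\tilde g(y):=\sup_{|h|\le2\delta}g(y+h),\qquad h_u:=\sum_{J:\,u\in\mathcal E_J}g_J\mathbf 1_J .
\]
We have $\E_ug(x+ta_u)\le A^{\mu_m}_t\tilde g(x)$. Thus \eqref{rep} and \eqref{disint} yield
\[
|A_t^{\sigma_n}f(x)|\lesssim n^2\rho^{1/2}\big(A_t^{\mu_{n-1}}|f|(x)+A_t^{\mu_m}\tilde g(x)\big)+B\,\E_uh_u(x+ta_u).
\]
Here $\|\tilde g\|_p\lesssim\|g\|_p\lesssim\|f\|_p$. The bound on $\#\mathcal E_J$ gives
\[
\E_u\|h_u\|_p^p\le B^CK_m^{-1}\|g\|_p^p .
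\]
Now apply Proposition~\ref{nik} at generation $m$, and use $2^m\le B$.
\end{proof}

\begin{cor}\label{decay}
We have $\|M_{\sigma_n}\|_{p\to p}\lesssim2^{-\sqrt n/3}$ for $p=1/\alpha$. For $1/\alpha<p<\infty$, there is $c=c(p)>0$ such that $\|M_{\sigma_n}\|_{p\to p}\lesssim N_n^{-c}$.
\end{cor}

\begin{proof}
Let $p=1/\alpha$ and $m=n-1$. Then $B=2^n$ and $\rho\le2^{-\sqrt n}$. By \eqref{size}, the last term in Proposition~\ref{gen} satisfies
\[
2^{Cn}(N_m^\alpha/K_m)^\alpha\le2^{Cn-\frac23\alpha(n-1)^{3/2}} .
\]
Therefore $\|M_{\sigma_n}\|_{p\to p}\lesssim2^{-\sqrt n/3}(1+\mathfrak m_{n-1})$. Since $\mathfrak m_n\le\mathfrak m_{n-1}+\|M_{\sigma_n}\|_{p\to p}$ and $\sum_n2^{-\sqrt n/3}<\infty$, the sequence $(\mathfrak m_n)$ is bounded. This proves the first claim. By interpolation with $L^\infty$, the sequence $(\mathfrak m_n)$ is bounded for larger $p$ as well.

Let $1/\alpha<p\le p_1$ and $m=\lfloor(1-\epsilon)n\rfloor$. For large $n$ we have $N_n^\epsilon\le B\le N_n^{3\epsilon}$. Proposition~\ref{gen} gives the bound
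\[
n^2B^{(1/p-\alpha)/2}+B^CN_m^{1/p-\alpha},
\]
which is $O(N_n^{-c})$ if $\epsilon$ is small. Interpolation with $L^\infty$ covers $p>p_1$.
\end{proof}

\subsection{The supremum over all dilations}
We use a bootstrapping argument in the manner of Nagel, Stein and Wainger \cite{NSW}.

\begin{proof}[Proof of the sufficient part of Theorem~\ref{main}]
It is enough to treat $p=1/\alpha$. Let $\mathfrak M_n$ be the $L^p$ norm of $\M_{\mu_n}$, which is finite by the Hardy--Littlewood theorem. Fix $n$ and put
\[
T_kf:=\sup_{2^k\le t\le2^{k+1}}|A_t^{\sigma_n}f| .
\]
By scaling and Corollary~\ref{decay}, the map $(f_k)\mapsto(T_kf_k)$ has norm $O(2^{-\sqrt n/3})$ on $L^p(\ell^p)$. By positivity of $\mu_n$ and $\mu_{n-1}$, it has norm at most $\mathfrak M_n+\mathfrak M_{n-1}$ on $L^p(\ell^\infty)$. Let $s:=\max\{p,2\}$ and $\theta:=p/s$. By interpolation, its norm on $L^p(\ell^s)$ is
\begin{equation}\label{vv}
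O\big(2^{-\theta\sqrt n/3}(1+\mathfrak M_n+\mathfrak M_{n-1})\big).
\end{equation}

Choose $\chi\in C_c^\infty(-1,1)$ with $\int\chi=1$, and let $S_jf:=f*\chi_{2^j}$. For an integer $L\ge1$, decompose
\[
f=S_{k+L}f+\sum_{l=-L}^{L-1}(S_{k+l}-S_{k+l+1})f+(f-S_{k-L}f).
\]
By the Littlewood--Paley inequality, each of the $2L$ middle terms contributes at most \eqref{vv} times $\|f\|_p$ to $\|\sup_kT_kf\|_p$.

We bound the two outer terms pointwise. By scaling we may take $k=0$. Let $\mathbf M$ be the Hardy--Littlewood maximal operator. Since $\sigma_n$ has mean zero and $\|\sigma_n\|_1\le2$,
\[
T_0S_Lf\lesssim2^{-L}\mathbf Mf .
\]
For $t\in[1,2]$, the kernel of $A_t^{\sigma_n}(\mathrm{Id}-S_{-L})$ is supported in $[-5,5]$. It has supremum $O(N_n)$. Its $L^1$ norm is $O(N_n2^{-L})$, by the bound on the total variation of $\sigma_n$. Hence, for a fixed $\tau\in(1,p)$, H\"older's inequality gives
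\[
T_0(f-S_{-L}f)\lesssim N_n2^{-L(1-1/\tau)}(\mathbf M|f|^\tau)^{1/\tau}.
\]

Taking $L=Cn^2$ with $C$ large, we arrive at
\[
\mathfrak M_n\le\mathfrak M_{n-1}+\varepsilon_n(1+\mathfrak M_n+\mathfrak M_{n-1}),\qquad\varepsilon_n\lesssim n^22^{-\theta\sqrt n/3}.
\]
Since $\sum\varepsilon_n<\infty$, the sequence $(\mathfrak M_n)$ is bounded. For $f\in C_c(\R)$, weak convergence gives $\M_\mu f\le\liminf_n\M_{\mu_n}f$. Fatou's lemma completes the proof of the inequality. The lower bound for the dimension is proved in Section~\ref{s:nec}.
\end{proof}

\section{Variational inequalities}\label{s:var}

\begin{proof}[Proof of the sufficient part of Theorem~\ref{var}]
Let $P_\lambda$, for dyadic $\lambda\ge1$, be Littlewood--Paley projections to $\lambda/2\le|\xi|\le2\lambda$. The remaining low-frequency part of $f$ contributes $O(|f|*\zeta)$ to $V_rf$.

We first show that, for $1/\alpha<p<\infty$,
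\begin{equation}\label{bottom}
\|M_\mu P_\lambda f\|_p\lesssim\lambda^{-c}\|f\|_p .
\end{equation}
Let $n$ be the largest integer with $N_n\le\lambda^{(1-1/p)/2}$, and write $\mu=\mu_n+\sum_{j>n}\sigma_j$. Corollary~\ref{decay} handles the sum. For the first term, write $P_\lambda f=\lambda^{-1}g'$, where $g$ has frequencies $O(\lambda)$ and $\|g\|_p\lesssim\|f\|_p$. Integration by parts gives
\[
M_{\mu_n}P_\lambda f(x)\lesssim N_n\lambda^{-1}\sup_{|h|\le4}|g(x+h)| .
\]
The right side has $L^p$ norm $O(N_n\lambda^{1/p-1}\|f\|_p)$, which proves \eqref{bottom}.

Next, let $n\ge1$ be the least integer with $N_n\ge2\lambda$, so that $2^{Cn}\lesssim_\epsilon\lambda^\epsilon$ for every $\epsilon>0$. We apply Proposition~\ref{mixed} to the constant family $f_w=P_\lambda f$, suitably normalized, with two choices of $\beta$.

If $\beta=0$, then $1/p=\alpha/2$ and $D=1$. If $\beta=2/(2-\alpha)$, then $1/p=\alpha-\alpha^2/2$ and $p/\beta=1/\alpha$, so $D\lesssim1$ by Theorem~\ref{main}. Therefore
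\begin{equation}\label{top}
\|V_{2/\alpha}P_\lambda f\|_p\lesssim_\epsilon\lambda^\epsilon\|f\|_p,\qquad\frac1p\in\Big\{\frac\alpha2,\ \alpha-\frac{\alpha^2}2\Big\}.
\end{equation}

Fix measurable times $t_1(x)<\dots<t_L(x)$. The corresponding increments of $A^\mu_tP_\lambda f$ define a linear operator from $L^p$ to $L^p(\ell^r)$. We interpolate \eqref{top} with \eqref{bottom}, which is the case $r=\infty$. This gives a negative power of $\lambda$ whenever $(1/p,1/r)$ lies in the interior of the trapezoid with vertices
\[
(0,0),\quad(\alpha,0),\quad(\alpha-\alpha^2/2,\alpha/2),\quad(\alpha/2,\alpha/2).
\]
That interior is the region in the theorem, and summing in $\lambda$ finishes the proof.
\end{proof}

\section{Necessary conditions}\label{s:nec}

\subsection{Maximal operators}
Let $\nu$ be a probability measure on $[1,2]$, and suppose that $M_\nu$ is bounded on $L^p$. Fix $a_0\in[1,2]$ and a continuous $f$ with $\mathbf 1_{[-2\delta,2\delta]}\le f\le\mathbf 1_{[-3\delta,3\delta]}$. For $x\in[-2a_0,-a_0]$, the choice $t=-x/a_0$ gives $M_\nu f(x)\ge\nu([a_0-\delta,a_0+\delta])$. Hence
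\begin{equation}\label{frost}
\nu(I)\lesssim|I|^{1/p}\quad\text{for every interval }I .
\end{equation}
By the mass distribution principle, any set carrying $\nu$ has Hausdorff dimension at least $1/p$. This proves the last assertion of Theorem~\ref{main}. Applied to $\mu$ with $p=1/\alpha$, it shows that $\operatorname{supp}\mu$ has dimension exactly $\alpha$.

For Corollary~\ref{cor}, take the $d$-fold product of $\mu$, with $\alpha=s/d$. Its support has dimension $s$. Conversely, the product of $d$ copies of the test function above shows that boundedness on $L^p$ forces $\nu(Q)\lesssim\delta^{d/p}$ for cubes $Q$ of side $\delta$. Thus $s\ge d/p$.

\subsection{Variation operators}

\begin{prop}
Suppose that $V_r$ is bounded on $L^p(\R)$, where $p,r<\infty$. Then

\textnormal{(a)} $1/r\le\alpha/2$.

\textnormal{(b)} $1/p\le\alpha(1-1/r)$.
\end{prop}

\begin{proof}
(a) Since $V_r$ decreases with $r$, we may assume $r\ge2$. Test on $e(\xi y)$ times a fixed cutoff equal to $1$ on $[0,5]$. This shows that $\widehat\mu$ has uniformly bounded $r$-variation on the intervals $\pm[R,2R]$.

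Let $d\nu(a):=(1-e(-a/4))\,d\mu(a)$, so that $\widehat\nu(\xi)=\widehat\mu(\xi)-\widehat\mu(\xi+1/4)$. Summing along progressions of step $1/4$ gives $\int_{R\le|\xi|\le2R}|\widehat\nu|^r\lesssim1$ for $R\ge1$. By Plancherel's theorem and H\"older's inequality,
\[
\|\nu*\Phi_{1/N_n}\|_2^2\lesssim N_n^{1-2/r}\log N_n .
\]
On the other hand, $\operatorname{Re}\nu\ge\mu$, and so $|\nu*\Phi_{1/N_n}|\ge\mu_n$. The Cauchy--Schwarz inequality gives $\|\mu_n\|_2^2\ge N_n/K_n$. Letting $n\to\infty$ and using \eqref{size}, we get $2/r\le\alpha$.

(b) Fix $\epsilon>0$. Let $n'=\lceil(1+\epsilon)n\rceil$ and $\delta=1/N_{n'}$. Take a continuous $f$ with $\mathbf 1_{[-4\delta,4\delta]}\le f\le\mathbf 1_{[-8\delta,8\delta]}$. For $x\in[-3,-2]$ and $s\in[1,2]$, the time $t=-x/s$ lies in $[1,3]$. The function $F(s):=A^\mu_{-x/s}f(x)$ satisfies
\[
\mu([s-\delta,s+\delta])\le F(s)\le\mu([s-8\delta,s+8\delta]).
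\]

Consider an interval $J=[a_u,a_u+1/N_n]$ with $u\in\W_n$. At the point $s=a_v$, where $v\in\W_{n'}$ and $v\succ u$, we have $F(s)\ge1/K_{n'}$. By \eqref{frost}, the mean of $F$ over $J$ is $O(\delta N_n^{1-\alpha})$, and this is $o(1/K_{n'})$ by \eqref{size}. So $F$ oscillates by at least $1/(2K_{n'})$ on $J$ when $n$ is large.

By \eqref{frost} again, there are $\gtrsim N_n^\alpha$ distinct intervals $J$. By scaling, the $r$-variation over $t\in[1,4]$ is also bounded on $L^p$. Therefore
\[
N_n^{\alpha/r}K_{n'}^{-1}\lesssim N_{n'}^{-1/p}.
\]
Letting $n\to\infty$ and then $\epsilon\to0$ gives $\alpha/r-\alpha\le-1/p$.
\end{proof}

This completes the proof of Theorem~\ref{var}.

\begin{thebibliography}{99}

\bibitem{BORSS} D. Beltran, R. Oberlin, L. Roncal, A. Seeger and B. Stovall, \emph{Variation bounds for spherical averages}, Math. Ann. 382 (2022), 459--512.

\bibitem{Bo1} J. Bourgain, \emph{Averages in the plane over convex curves and maximal operators}, J. Anal. Math. 47 (1986), 69--85.

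\bibitem{Bo2} J. Bourgain, \emph{Bounded orthogonal systems and the $\Lambda(p)$-set problem}, Acta Math. 162 (1989), 227--245.

\bibitem{FR} S. Foucart and H. Rauhut, \emph{A Mathematical Introduction to Compressive Sensing}, Birkh\"auser, 2013.

\bibitem{GIOW} L. Guth, A. Iosevich, Y. Ou and H. Wang, \emph{On Falconer's distance set problem in the plane}, Invent. Math. 219 (2020), 779--830.

\bibitem{JSW} R. L. Jones, A. Seeger and J. Wright, \emph{Strong variational and jump inequalities in harmonic analysis}, Trans. Amer. Math. Soc. 360 (2008), 6711--6742.

\bibitem{La} I. {\L}aba, \emph{Maximal operators and decoupling for $\Lambda(p)$ Cantor measures}, Ann. Fenn. Math. 46 (2021), 163--186.

\bibitem{LP} I. {\L}aba and M. Pramanik, \emph{Maximal operators and differentiation theorems for sparse sets}, Duke Math. J. 158 (2011), 347--411.

\bibitem{LW} I. {\L}aba and H. Wang, \emph{Decoupling and near-optimal restriction estimates for Cantor sets}, Int. Math. Res. Not. (2018), 2944--2966.

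\bibitem{LLZZ} J. Lee, S. Lee, F. Zhang and S. Zhao, \emph{Two-parameter variational estimates for averages over tori}, arXiv preprint, September 2026.

\bibitem{NSW} A. Nagel, E. M. Stein and S. Wainger, \emph{Differentiation in lacunary directions}, Proc. Nat. Acad. Sci. U.S.A. 75 (1978), 1060--1062.

\bibitem{RdF} J. L. Rubio de Francia, \emph{Maximal functions and Fourier transforms}, Duke Math. J. 53 (1986), 395--404.

\bibitem{RV} M. Rudelson and R. Vershynin, \emph{On sparse reconstruction from Fourier and Gaussian measurements}, Comm. Pure Appl. Math. 61 (2008), 1025--1045.

\bibitem{SS} P. Shmerkin and V. Suomala, \emph{New bounds on Cantor maximal operators}, Rev. Un. Mat. Argentina 64 (2022), 69--86.

\bibitem{St} E. M. Stein, \emph{Maximal functions. I. Spherical means}, Proc. Nat. Acad. Sci. U.S.A. 73 (1976), 2174--2175.

\bibitem{Zu} D. Zuckerman, \emph{Randomness-optimal oblivious sampling}, Random Structures Algorithms 11 (1997), 345--367.

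\end{thebibliography}

\end{document}
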